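\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\bbC}{{\mathbb{C}}}
\newcommand{\calH}{{\mathcal{H}}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{t0}{Theorem}
\newtheorem*{t1}{Theorem 1}
\newtheorem*{t2}{Theorem 2}
\newtheorem*{t3}{Theorem 3}

\begin{document}
\title[Almost Everywhere Convergence of Pad\'e Approximants]
{Almost Everywhere Convergence\\ of Pad\'e Approximants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi_n$ be the diagonal Pad\'e approximants to a function $f$ that is
meromorphic in $\bbC$, with characteristic $T(r)$. We show that the full
sequence $\pi_n$ converges to $f$ almost everywhere if
$\int^\infty \log^+T(r)\,(r^3\log\log r)^{-1}\,dr<\infty$. Edrei proved such
convergence in 1975 for functions of order less than $2$. For every function of
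finite order, we show that the set of divergence has Hausdorff dimension zero. An
example shows that our growth condition is exact, even for entire functions, as is
its analog for each Hausdorff measure $\calH^\alpha$, $0<\alpha<2$.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

Let $f(z)=\sum_{j\ge0}c_jz^j$ be a power series. For each $n$, there are
polynomials $P$ and $Q\not\equiv0$ with
\begin{equation}\label{1.1}
\deg P\le n,\qquad \deg Q\le n,\qquad Qf-P=O(z^{2n+1}).
\end{equation}
The ratio $\pi_n=P/Q$ does not depend on the solution chosen. It is the $n$th
diagonal Pad\'e approximant to $f$. We write $\pi_n=P_n/Q_n$ in lowest terms.

Our subject is the pointwise convergence of the full sequence $\pi_n$ when $f$ is
meromorphic in $\bbC$ and analytic at $0$. Three facts are well known (see
\cite{BGM,Lub03} for background):
\begin{itemize}
\item[(1)] $\pi_n\to f$ in planar measure, and even in capacity, on bounded sets
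(Nuttall \cite{Nut}, Pommerenke \cite{Pom}).
\item[(2)] There is an entire $f$ for which $\pi_n(z)$ is unbounded at every
$z\ne0$ (Wallin \cite{Wal}; see also Lubinsky \cite{Lub83}).
\item[(3)] If $f$ is entire and $c_j\to0$ fast enough, then $\pi_n\to f$ almost
everywhere (Wallin \cite{Wal}).
\end{itemize}

So one asks how fast $f$ may grow before almost everywhere convergence is lost.
The best answer we know of is the following.

\begin{t0}[Edrei \cite{Edr}]
If $f$ has order less than $2$, then $\pi_n\to f$ almost everywhere. The same
holds if $f$ is meromorphic on the sphere apart from finitely many essential
singularities whose orders have sum less than $2$.
\end{t0}

The number $2$ arises as follows. If $f$ has order less than $\rho$, the proof of
(1) shows that $\pi_n$ is close to $f$ in the unit disk outside a set of area
$O(n^{-2/\rho})$, and these areas are summable when $\rho<2$. For a single $n$,
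there is no room to improve this kind of estimate.

\smallskip
\noindent{\bf Example.} For $R\ge1$, the polynomial
$g(z)=(4R)^{-n-1}\sum_{i=0}^{n+1}\binom{2n-i}{n-1}z^i$ is bounded by $1$ on
$\abs z\le R$. Its $n$th approximant is
$g(z)\pm(4R)^{-n-1}z^{2n+1}(1-z)^{-n}$ (see Section~\ref{s4}). All $n$ poles sit
at one point, and the error exceeds $1$ on a disk of radius comparable to $1/R$.

\smallskip
We will show that such a concentration of poles is rare as $n$ varies. As a
result, the true threshold is not at any finite order. Let $T(r)$ be the
Nevanlinna characteristic of $f$, and let $\calH^\alpha$ be $\alpha$-dimensional
Hausdorff measure.

\begin{t1}
Let $f$ be meromorphic in $\bbC$ and analytic at $0$, and let $0<\alpha\le2$. If
\begin{equation}\label{1.2}
\int^\infty\frac{\log^+T(r)}{r^{1+\alpha}\log\log r}\,dr<\infty,
\end{equation}
then $\abs{f(z)-\pi_n(z)}^{1/n}\to0$ for all $z$ outside a set of
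$\calH^\alpha$-measure zero. In particular, if $f$ has finite order, then
$\pi_n\to f$ outside a set of Hausdorff dimension zero.
\end{t1}

\begin{t2}
Let $0<\alpha\le2$, and let $\varphi(r)\ge r$ be nondecreasing on $[1,\infty)$,
with
\begin{equation}\label{1.3}
\int^\infty\frac{\log\varphi(r)}{r^{1+\alpha}\log\log r}\,dr=\infty.
\end{equation}
Then there is an entire $f$ with $\log\max_{\abs z=r}\abs{f(z)}\le\varphi(r)$ for
large $r$, such that $\pi_n(z)$ is unbounded at each point of a set of infinite
$\calH^\alpha$-measure. If $\alpha=2$, this set can be taken to be
$\bbC\setminus\{0\}$.
\end{t2}

For instance, the bound $\log T(r)\le r^2/(\log r\,(\log\log r)^\varepsilon)$ for
large $r$ forces convergence almost everywhere if $\varepsilon>0$. If
$\varepsilon=0$, it permits divergence at every $z\neq0$.

That spurious poles should be rare is suggested by a theorem of Denisov and Simon \cite{DS}, which
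sharpens work of Ambroladze \cite{Amb}: two consecutive orthogonal polynomials
cannot both vanish close to a point outside the support of the measure. They
detect a zero by dividing it out and comparing norms, and they link the two
polynomials through the Christoffel--Darboux kernel. Beckermann \cite{Bec} has
related results for bounded complex Jacobi matrices. Pad\'e denominators are
reversed orthogonal polynomials, but here there is no positivity and no bound on
the recursion coefficients. What survives is a restriction on \emph{clusters} of
zeros, and it needs no hypothesis on $f$. Write $D(z,r)$ for the open disk with
center $z$ and radius $r$. Zeros and poles are always counted with multiplicity.

\begin{t3}
There is an absolute constant $C$ with the following property. Let $f$ be any
formal power series, let $1\le\mu\le N$ be integers, and let $r>0$. Then the set
\[
\{z\mid \text{for some $n\le N$, $\pi_n$ has at least $\mu$ poles in $D(z,r)$}\}
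\]
can be covered by at most $C(N/\mu)^2$ closed disks of radius $C(N/\mu)r$.
\end{t3}

Thus, when $\mu$ is comparable to $N$, a bounded number of disks serves all $N$
approximants. The one deep input to the proof is a theorem of Karp and Purbhoo
\cite{KP} on Wronskians, which we state below.

Section~\ref{s2} contains the proof of Theorem~3, and Section~\ref{s3} derives
Theorem~1 from it. A remark there also removes the bound $2$ from the second half
of Edrei's theorem. The example that proves Theorem~2 is in Section~\ref{s4}.

\section{Clusters of Poles}\label{s2}

On the diagonal, the Christoffel--Darboux kernel is a multiple of the Wronskian of
two consecutive orthogonal polynomials. To handle many indices at once, we use the
Wronskian of a larger space, spanned by polynomial multiples of these two. This way
of enlarging a Wronskian is the one Osgood \cite{Osg} and Steinmetz \cite{Ste} used
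for moving targets in Nevanlinna theory.

Let $V$ be a space of polynomials of dimension $d$. Choose a basis
$v_1,\dots,v_d$ whose Wronskian is monic:
\begin{equation}\label{2.1}
W(z)=\det\biggl[\frac{v_j^{(k-1)}(z)}{(k-1)!}\biggr]_{j,k=1}^d
=\prod_{i=1}^L(z-w_i).
\end{equation}
The points $w_i$ depend only on $V$. For a set $I=\{i_1<\dots<i_d\}$ of
nonnegative integers, let $\Delta_I$ be the determinant whose $(j,k)$ entry is the
coefficient of $z^{i_k}$ in $v_j$. Let $\lambda(I)$ be the partition with parts
$i_k-(k-1)$, and let $\sigma(I)=\sum_k i_k-\binom d2$ be its size. By the
Cauchy--Binet formula,
\begin{equation}\label{2.2}
W(z)=\sum_I\kappa_I\Delta_Iz^{\sigma(I)},\qquad
\kappa_I=\prod_{j<k}\frac{i_k-i_j}{k-j}\ge1.
\end{equation}

We need to limit the cancellation in this sum. Given a unitary representation of
the symmetric group $S_L$, a set $X\subset\{1,\dots,L\}$, and a partition
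$\lambda$ of $\#X$ with irreducible character $\chi^\lambda$, put
\[
\Pi_X^\lambda=\frac{\chi^\lambda(1)}{(\#X)!}\sum_{g\in S_X}\chi^\lambda(g)\,g.
\]
This is the orthogonal projection onto the $\lambda$-isotypic subspace for the
subgroup $S_X$. For fixed $X$, these projections sum to the identity. The
following is part of the main theorem of \cite{KP}, which builds on work of Mukhin,
Tarasov, and Varchenko \cite{MTV}.

\begin{t0}[Karp--Purbhoo \cite{KP}]
For every $V$ as above, there is a unit vector $\xi$ in an irreducible unitary
representation of $S_L$ such that, for all $I$,
\begin{equation}\label{2.3}
\sum_{\#X=\sigma(I)}\Bigl(\prod_{i\notin X}(-w_i)\Bigr)\Pi_X^{\lambda(I)}\xi
=\kappa_I\Delta_I\,\xi.
\end{equation}
\end{t0}

In \cite{KP}, the zeros are written $-z_i$ and minors are taken in the basis
$z^i/i!$. The normalized Pl\"ucker coordinate $\Delta^\lambda$ of that paper is
related to ours by
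$\kappa_I\Delta_I=\chi^\lambda(1)\Delta^\lambda/\sigma(I)!$, where
$\lambda=\lambda(I)$.

\begin{lemma}\label{L2.1}
For every $s>0$,
\begin{equation}\label{2.4}
\sum_I\abs{\Delta_I}\,s^{\sigma(I)}\le\prod_{i=1}^L(s+\abs{w_i}).
\end{equation}
\end{lemma}

\begin{proof}
Take the inner product of \eqref{2.3} with $\xi$. Since $\kappa_I\ge1$,
\[
\abs{\Delta_I}\le\sum_{\#X=\sigma(I)}\|\Pi_X^{\lambda(I)}\xi\|^2
\prod_{i\notin X}\abs{w_i}.
\]
Multiply by $s^{\sigma(I)}$ and sum over $I$. The map $I\mapsto\lambda(I)$ is
injective, and $\sum_\lambda\|\Pi_X^\lambda\xi\|^2=1$ for each $X$. So the sum is
at most $\sum_Xs^{\#X}\prod_{i\notin X}\abs{w_i}$, which is the right side of
\eqref{2.4}.
\end{proof}

The next lemma resembles \cite[Lemma~2.1]{DS}. We divide out a whole
cluster of zeros, and compare volumes in place of norms.

\begin{lemma}\label{L2.2}
Let $q\not\equiv0$ be a polynomial with at least $\mu$ zeros in $D(z_0,r)$. If
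$q,zq,\dots,z^{t-1}q$ all lie in $V$, then
\begin{equation}\label{2.5}
t\mu\le3d^2+15\sum_{i=1}^L\min\biggl(1,\frac r{\abs{w_i-z_0}}\biggr).
\end{equation}
\end{lemma}

\begin{proof}
After an affine change of variable, $z_0=0$ and $r=1$. Let $\|\cdot\|_s$ be the
$L^2$ norm for normalized arc length on $\abs z=s$. Let $G(s)$ be the Gram
determinant of $v_1,\dots,v_d$ for this norm. By Cauchy--Binet,
$G(s)=s^{d(d-1)}\sum_I\abs{\Delta_I}^2s^{2\sigma(I)}$, so Lemma~\ref{L2.1} gives
\begin{equation}\label{2.6}
G(5)^{1/2}\le5^{d^2/2}\prod_i(5+\abs{w_i}).
\end{equation}

Let $b$ be the product of the Blaschke factors $5(z-a)/(25-\bar az)$ over $\mu$
zeros $a$ of $q$ in the unit disk. Then $\abs b=1$ on $\abs z=5$, and
$\abs b\le2^{-\mu}$ on $\abs z=1$. If $v$ is a polynomial multiple of $q$, then
$v/b$ is a polynomial, and so
\[
\|v\|_1\le2^{-\mu}\|v/b\|_1\le2^{-\mu}\|v/b\|_5=2^{-\mu}\|v\|_5.
\]
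Every $v\in V$ obeys $\|v\|_1\le\|v\|_5$. Take a basis of $V$, orthonormal for
$\|\cdot\|_5$, whose first $t$ elements are multiples of $q$. The ratio
$G(1)/G(5)$ is independent of the basis, so Hadamard's inequality gives
\begin{equation}\label{2.7}
G(1)^{1/2}\le2^{-t\mu}G(5)^{1/2}.
\end{equation}

If $\abs z=\frac12$, Cauchy's formula gives
$\abs{v^{(k-1)}(z)}/(k-1)!\le2^k\|v\|_1$. Apply Hadamard's inequality to the
Wronskian of a basis that is orthonormal for $\|\cdot\|_1$. Its $k$th column has
length at most $2^k$, so $\abs{W(z)}\le2^{d^2}G(1)^{1/2}$. By Jensen's formula,
\begin{equation}\label{2.8}
\prod_i\max(\tfrac12,\abs{w_i})\le2^{d^2}G(1)^{1/2}.
\end{equation}

Together, \eqref{2.6}--\eqref{2.8} show that
\[
2^{t\mu}\le(2\sqrt5\,)^{d^2}\prod_i
\biggl(1+\frac5{\max(\frac12,\abs{w_i})}\biggr).
\]
The $i$th factor is at most $\exp(10\min(1,\abs{w_i}^{-1}))$. Taking logarithms
gives \eqref{2.5}.
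\end{proof}

\begin{proof}[Proof of Theorem 3]
The approximants $\pi_n$, $n\le N$, have at most $N^2$ poles in all. This settles
the case $\mu<96$. So let $\mu\ge96$ and $t=\lfloor\mu/96\rfloor$.

Suppose first that $\det[c_{i+j+1}]_{i,j=0}^{n-1}\ne0$ for $1\le n\le N+1$. Then
the linear functional $x^j\mapsto c_{j+1}$ has monic orthogonal polynomials
$p_0,\dots,p_{N+1}$. The polynomial $q_n(z)=z^np_n(1/z)$ is a denominator $Q$ in
\eqref{1.1}, and the three-term recursion takes the form
\begin{equation}\label{2.9}
q_{n+1}=(1-b_{n+1}z)q_n-a_n^2z^2q_{n-1}
\end{equation}
with complex $a_n$, $b_n$. We prove the theorem with the zeros of $q_n$ in place
of the poles of $\pi_n$.

Split $\{1,\dots,N\}$ into at most $2N/t\le384N/\mu$ runs of at most $t$
consecutive integers. For a run that starts at $m$, let
\[
V=\{Aq_m+Bq_{m+1}\mid\deg A\le 2t-2,\ \deg B\le2t-2\}.
\]
Then $d\le4t$. Elements of $V$ have degree at most $3N$, so $L\le12tN$. By
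\eqref{2.9} and induction, $q_{m+j}=A_jq_m+B_jq_{m+1}$, where $A_j$ and $B_j$ have
degree at most $j$. Hence $q_n,zq_n,\dots,z^{t-1}q_n\in V$ for every $n$ in the
run.

Let $D(z_0,r)$ contain $\mu$ zeros of one of these $q_n$. Since
$3d^2\le48t^2\le t\mu/2$, the sum in \eqref{2.5} is at least $t\mu/30$. Put
$\rho=720(N/\mu)r$. The $w_i$ outside $D(z_0,\rho)$ contribute at most
$Lr/\rho\le t\mu/60$ to that sum. So $D(z_0,\rho)$ contains at least $t\mu/60$ of
the $w_i$. It follows that a $2\rho$-separated set of such points $z_0$ has at
most $60L/(t\mu)\le720N/\mu$ elements. The closed disks of radius $2\rho$ about a
maximal such set cover all the $z_0$. Summing over the runs proves the theorem in
this case.

A general $f$ is a coefficientwise limit of series $f^{(k)}$ of the kind just
treated. Normalize each $q_n^{(k)}$ to have a coefficient vector of length one.
Pass to a subsequence along which these polynomials converge for all $n\le N$, and
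along which the centers of the covering disks converge on the Riemann sphere. The
limit of $q_n^{(k)}$ is a denominator in \eqref{1.1} for $f$, so it is divisible
by $Q_n$. If $D(z_0,r)$ contains $\mu$ zeros of $Q_n$, then by Hurwitz's theorem
it contains $\mu$ zeros of $q_n^{(k)}$ for all large $k$. Thus $z_0$ lies in one
of the limiting closed disks.
\end{proof}

\section{Convergence Outside a Null Set}\label{s3}

Let $\calH^\alpha_\infty(E)$ be the infimum of $\sum r_i^\alpha$ over all covers
of $E$ by disks of radii $r_i$. It vanishes exactly when $\calH^\alpha(E)$ does.
For one monic polynomial $u$ of degree $\ell$, Cartan's lemma says that
$\calH^\alpha_\infty(\{\abs u<\delta^\ell\})\le C_\alpha\delta^\alpha$. With
Theorem~3, Cartan's argument gives the same bound for all the denominators
simultaneously.

\begin{lemma}\label{L3.1}
Let $E(N,\delta)$ be the set of $z$ with $\abs z\le1$ such that
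$\abs{u(z)}<\delta^\ell$ for some monic divisor $u$ of one of $Q_1,\dots,Q_N$ and
some integer $\ell$ with $\max(\deg u,N/4)\le\ell\le N$. Then
\begin{equation}\label{3.1}
\calH^\alpha_\infty(E(N,\delta))\le C_\alpha\delta^\alpha,
\end{equation}
where $C_\alpha$ depends only on $\alpha>0$.
\end{lemma}

\begin{proof}
Let $\gamma=1+3/\alpha$. We may suppose $e^\gamma\delta\le1$, since otherwise the
unit disk is a suitable cover. Given $z$, $u$, $\ell$ as in the statement, put
$r_j=e^\gamma\delta(j/\ell)^\gamma\le1$ for $1\le j\le\ell$. Since
$\ell!\ge(\ell/e)^\ell$,
\[
\abs{u(z)}<\delta^\ell\le\prod_{j\le\ell}r_j\le\prod_{j\le\deg u}r_j.
\]
So for some $j$, the $j$th closest zero of $u$ to $z$ lies in $D(z,r_j)$. Let
$\mu$ be the power of $2$ with $\mu\le j<2\mu$. Then $u$ has at least $\mu$ zeros
in $D(z,(8e)^\gamma(\mu/N)^\gamma\delta)$.

For each $\mu$, Theorem~3 covers the points $z$ with this property. The
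contribution to $\calH^\alpha_\infty$ is at most a constant times
\[
(N/\mu)^{2+\alpha}(\mu/N)^{\gamma\alpha}\delta^\alpha=(\mu/N)\delta^\alpha.
\]
Now sum over the powers of $2$ up to $N$.
\end{proof}

From here on, $f$ is as in Theorem~1. We normalize $Q_n=u_nv_n$, where $u_n$ is
monic with all its zeros in $\abs z\le2$, and $v_n$ has all its zeros in
$\abs z>2$, with $v_n(0)=1$. Then
\begin{equation}\label{3.2}
\abs{Q_n}\le5^n\ \text{ on }\abs z\le3,\qquad
\abs{v_n}\ge2^{-\deg v_n}\ \text{ on }\abs z\le1.
\end{equation}
The following is the standard estimate behind the Nuttall--Pommerenke theorem.

\begin{lemma}\label{L3.2}
Let $n\ge1$ and $0<\rho\le3$. Suppose $A$ and $B$ are polynomials of degree at
most $n$ such that $Bf$ is analytic and $\abs{Bf-A}\le\varepsilon$ on
$\abs z\le\rho$. Then $\abs{B(Q_nf-P_n)}\le20^n\varepsilon$ on $\abs z\le\rho$.
\end{lemma}

\begin{proof}
In a solution of \eqref{1.1}, we may cancel any common factor that does not vanish
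at $0$. So $(P,Q)=(z^sP_n,z^sQ_n)$ is a solution for some $s\ge0$. In the identity
\[
B(Qf-P)=Q(Bf-A)+(QA-BP),
\]
the left side is $O(z^{2n+1})$ and the last term has degree at most $2n$. Thus the
left side is $Q(Bf-A)$ with its first $2n+1$ Taylor terms removed. By Cauchy's
estimates, it is at most $(2n+2)\rho^s5^n\varepsilon$ on $\abs z=\rho$. Divide by
$z^s$ and use the maximum principle.
\end{proof}

\begin{proof}[Proof of Theorem 1]
Condition \eqref{1.2} is unchanged by dilating the variable, so we need only treat
$\abs z\le1$. Let $h=\prod(1-z/a)$, taken over the poles $a$ of $f$ in
$\abs z\le4$. Fix $\theta\in(0,1)$. It suffices to show that, outside a set of
$\calH^\alpha$-measure zero,
\begin{equation}\label{3.3}
\abs{h(z)(f(z)-\pi_n(z))}\le\theta^n
\end{equation}
for all large $n$. Below, $C$ denotes various constants that depend only on $f$,
$\theta$, and $\alpha$. For a large integer $j$, put
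\[
R=2^j,\qquad N_j=R\,(1+T(6R)),\qquad \eta=j^{-1/2}.
\]

\smallskip
\noindent\emph{Step 1: a bound for every index.} We claim that
\begin{equation}\label{3.4}
\abs{h(Q_nf-P_n)}\le(C/R)^n\qquad\text{for }\abs z\le3,\ n\ge N_j.
\end{equation}
Let $B=\prod(1-z/a)$, taken over the poles of $f$ in $\abs z\le2R$. There are at
most $T(6R)$ of them, so $\deg B\le n$. The Poisson--Jensen formula on
$\abs z\le 2R$ gives
\[
\log\max_{\abs z=R}\abs{Bf}\le3T(2R)+CT(6R)\log R\le n.
\]
If $A$ is the Taylor polynomial of $Bf$ of degree $n$, it follows that
$\abs{Bf-A}\le(3e/R)^n$ on $\abs z\le3$. Also $\abs{B/h}\ge4^{-n}$ there. So
Lemma~\ref{L3.2} gives \eqref{3.4}.

\smallskip
\noindent\emph{Step 2: indices with many nearby poles.} Call $n\ge N_j$
\emph{heavy} if $\deg u_n>(1-\eta)n$. We claim that if $n$ is heavy, then
\begin{equation}\label{3.5}
\abs{h(Q_mf-P_m)}\le(C/R^2)^m\qquad
\text{for }\abs z\le1,\ \ \deg h+\eta n\le m\le n/2.
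\end{equation}
Write $hP_n=u_nA+A_1$ with $\deg A_1<\deg u_n$, and let $B=hv_n$. Both $A$ and $B$
have degree at most $\deg h+\eta n$, and
\[
Bf-A-\frac{A_1}{u_n}=\frac{h(Q_nf-P_n)}{u_n}.
\]
On $\abs z=3$ we have $\abs{u_n}\ge1$, so the right side is at most $(C/R)^n$
there. The Cauchy integral of $A_1/u_n$ over this circle vanishes at points inside
the circle. Hence $\abs{Bf-A}\le\frac32(C/R)^n$ on $\abs z\le1$. Apply
Lemma~\ref{L3.2} with index $m$ and $\rho=1$, and divide by $v_n$ using
\eqref{3.2}. Since $n\ge2m$, we get \eqref{3.5}.

\smallskip
\noindent\emph{Step 3: summation.} By block $k$ we mean the integers in
$(2^{k-1},2^k]$. Assign it to stage $j$ if $N_j\le2^{k-1}<N_{j+1}$. Every block
with $k$ large belongs to exactly one stage. Stage $j$ has at most
$K_j=1+\log_2N_{j+1}$ blocks.

By \eqref{3.2}, if $\abs{h(Q_nf-P_n)}\le\varepsilon^n$ on $\abs z\le1$, then
\eqref{3.3} holds at every point of this disk where
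$\abs{u_n}\ge(2\varepsilon/\theta)^n$. Let $s=\lfloor\log_2(\sqrt j/4)\rfloor$.
There are three cases for a block $k$ of stage $j$. In each case, we find a
$\delta$ such that \eqref{3.3} holds outside $E(2^k,\delta)$ for every index in
the block.

(a) \emph{Block $k$ has no heavy index.} For $n$ in the block, use \eqref{3.4} and
$\ell=\lfloor(1-\eta)n\rfloor$. Then $\ell\ge\max(\deg u_n,2^k/4)$ and
$n\ge(1+\eta)\ell$. So we can take $\delta=(C/R)^{1+\eta}$, which is at most a
constant times $2^{-j-\sqrt j}$.

(b) \emph{Some block $k'$ of stage $j$ with $k+2\le k'\le k+s$ has a heavy index
$n$.} Then $n/2\ge2^k$ and $\eta n\le2^{k-2}$. So \eqref{3.5} applies to every $m$
in block $k$. With $\ell=m$, we can take $\delta=C4^{-j}$.

(c) \emph{Neither {\rm(a)} nor {\rm(b)} holds.} By \eqref{3.4} with $\ell=n$, we
can take $\delta=C2^{-j}$.

Among $s$ consecutive blocks of the stage, at most two fall under (c). Indeed, if
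three did, the last would have a heavy index, and then the first would fall under
(b). Since $K_j\ge j\ge s$, at most $4K_j/s$ blocks fall under (c). Let $F_j$ be
the union of the sets $E(2^k,\delta)$ over stage $j$. By Lemma~\ref{L3.1},
\[
\calH^\alpha_\infty(F_j)
\le CK_j2^{-j\alpha}\Bigl(2^{-\alpha\sqrt j}+\frac1s\Bigr)
\le C\,\frac{j+\log^+T(12\cdot2^j)}{2^{j\alpha}\log j}.
\]
Since $T$ is nondecreasing, \eqref{1.2} implies that the right side is summable in
$j$. So the points that lie in infinitely many $F_j$ form a set of
$\calH^\alpha$-measure zero. At every other point of the unit disk, \eqref{3.3}
holds for all large $n$.
\end{proof}

{\it Remarks.} 1. Step~1 and Lemma~\ref{L3.1} do not use \eqref{1.2}. They show
that for every $f$ meromorphic in $\bbC$ and analytic at $0$,
\[
\max_{N/2<n\le N}\abs{f-\pi_n}^{1/n}\to0
\]
in planar measure on bounded sets. This is a maximal form of Nuttall's theorem.

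\smallskip
2. Let $f$ be analytic at $0$ and meromorphic on the sphere apart from finitely
many essential singularities, each of finite order. Then $\pi_n\to f$ outside a
set of dimension zero, whatever the orders are.

To see this, use Laurent splitting to write $f$ as a rational function plus a
finite sum $\sum F_i\circ\phi_i$. Here each $F_i$ is meromorphic of finite order
in $\bbC$, and $\phi_i$ is a M\"obius map that sends the $i$th singularity to
$\infty$. Let $K$ be a compact set that contains a disk about $0$ and on which $f$
is analytic. After a dilation, $K$ lies in the unit disk. Subtract finitely many
principal parts from each $F_i$, and approximate what is left as in Step~1, with
$R$ a small power of $n$. For some $c>0$ and all large $n$, this gives a reduced
fraction $A/B$ of degree at most $n$ that is within $n^{-cn}$ of $f$ on a fixed
neighborhood of $K$. Since $B$ has no zeros there, we can normalize it so that
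$C^{-n}\le\abs B\le C^n$ on $K$. The proof of Lemma~\ref{L3.2}, with Cauchy's
estimates taken on the disk about $0$, gives $\abs{Q_nf-P_n}\le(Cn^{-c})^n$ on
$K$. Lemma~\ref{L3.1} with $N=2^k$ and $\delta=CN^{-c}$ now gives a bound that is
summable in $k$ for every $\alpha>0$.

\section{An Example of Divergence at the Critical Growth}\label{s4}

In this section we prove Theorem~2. As in Wallin's example \cite{Wal}, and in the
example of dense zeros in \cite{DS}, we use longer and longer blocks of
coefficients, each aimed at one target point. Our blocks put a pole of nearly the
largest possible order at the target.

Let $\psi_j=\log\varphi(2^{j-2})$ for $j\ge2$, and let
\[
M_j=\biggl\lfloor\frac{\psi_j-\psi_{j-1}}{2\log(4j)}\biggr\rfloor,\qquad j\ge3.
\]
By \eqref{1.3}, $\sum_j\psi_j2^{-j\alpha}/\log(4j)=\infty$. Summation by parts
then gives $\sum_jM_j2^{-j\alpha}=\infty$. Let $j_1\le j_2\le\cdots$ list each
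$j\ge3$ exactly $M_j$ times, and put $R_k=2^{j_k}$. Thus
\begin{equation}\label{4.1}
R_k\to\infty,\qquad\sum_kR_k^{-\alpha}=\infty.
\end{equation}
Starting from $n_0=1$, define
\[
d_k=2n_{k-1}+1,\qquad m_k=j_kd_k,\qquad n_k=m_k+d_k,\qquad \nu_k=n_k+d_k+1.
\]
Note that $\nu_k\le2n_k$. Given points $\zeta_k$ with
$1/R_k\le\abs{\zeta_k}\le R_k/2$, let $f=\sum_{k\ge1}f_k$, where
\begin{equation}\label{4.2}
f_k(z)=\biggl(\frac{\abs{\zeta_k}}{4R_k}\biggr)^{\nu_k}
\sum_{i=d_k}^{\nu_k}\binom{2n_k-i}{m_k-1}\biggl(\frac z{\zeta_k}\biggr)^i.
\end{equation}
Put $\rho_k=2^{-15}\abs{\zeta_k}^2/R_k$. We will check three claims:
\begin{itemize}
\item[(1)] $f$ is entire, and $\log\max_{\abs z=r}\abs f\le\varphi(r)$ for large
$r$.
\item[(2)] $\abs{\pi_{n_k}-(f_1+\dots+f_k)}\ge2^{m_k}$ on $D(\zeta_k,\rho_k)$.
\item[(3)] The $\zeta_k$ can be chosen so that $\rho_k\to0$ and every $z\ne0$ lies
in infinitely many of the disks $D(\zeta_k,\rho_k^{\alpha/2})$.
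\end{itemize}

These imply Theorem~2. By (1) and (2), $\pi_n(z)$ is unbounded at each point of
$E=\limsup_kD(\zeta_k,\rho_k)$. If $\alpha=2$, then $E=\bbC\setminus\{0\}$ by (3).
If $\alpha<2$, we use the mass transference principle of Beresnevich and Velani
\cite{BV}. It says that if $\rho_k\to0$ and
$\limsup_kD(\zeta_k,\rho_k^{\alpha/2})$ has full Lebesgue measure in the plane,
then $\limsup_kD(\zeta_k,\rho_k)$ has infinite $\calH^\alpha$-measure.

\medskip
For claim 1, note that the binomial coefficients in \eqref{4.2} have sum at most
$4^{n_k}$. Hence
\[
\abs{f_k(z)}\le\bigl(\max(\abs{\zeta_k},\abs z)/R_k\bigr)^{\nu_k}.
\]
On $\abs z\le r$, a term with $R_k\ge2r$ is at most $2^{-\nu_k}$, so $f$ is
entire. Since $n_k\le4j_kn_{k-1}$,
\[
\log n_k\le\sum_{3\le j\le j_k}M_j\log(4j)\le\tfrac12\psi_{j_k}.
\]
So if $R_k<2r$, then $k\le n_k\le\varphi(r)^{1/2}$ and
$\abs{f_k}\le r^{2n_k}$ on $\abs z\le r$. Therefore
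\[
\max_{\abs z=r}\abs f\le1+\varphi(r)^{1/2}\,r^{2\varphi(r)^{1/2}}.
\]
As $\varphi(r)\ge r$, claim 1 follows.

For claim 2, drop the index $k$ from the parameters, and put $w=z/\zeta$ and
$c=(\abs\zeta/4R)^\nu$. Regard $\binom{2n-i}{m-1}$ as a polynomial in $i$ of
degree $m-1$. It vanishes for $\nu<i\le2n$. At $i=2n+1+l$, it equals
$(-1)^{m-1}\binom{m-1+l}{m-1}$. Thus, near $z=0$,
\begin{equation}\label{4.3}
\sum_{l<k}f_l+c\sum_{i\ge d}\binom{2n-i}{m-1}w^i
=\sum_{l\le k}f_l+(-1)^{m-1}\frac{c\,w^{2n+1}}{(1-w)^m}.
\end{equation}
On the left, the first sum has degree less than $d$. The second has the form
$w^dB(w)/(1-w)^m$ with $\deg B<m$. So \eqref{4.3} is a ratio of polynomials of
degree at most $m+d=n$. The right side is $f+O(z^{2n+1})$, because
$d_{k+1}=2n+1$. Hence \eqref{4.3} is $\pi_n$.

On $D(\zeta,\rho)$ we have $\abs w\ge\frac12$. Since $2n+1\le3m$, this gives
$\abs w^{2n+1}\ge2^{-3m}$. Also $\nu\le m+3d$, $\abs\zeta/4R\ge R^{-3}$, and
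$R^d=2^m$. So $c\ge2^{-9m}(\abs\zeta/4R)^m$. The last term of \eqref{4.3}
therefore has modulus at least
\[
\biggl(\frac{2^{-14}\abs\zeta^2}{R\,\abs{z-\zeta}}\biggr)^m\ge2^m,
\]
which is claim 2.

For claim 3, we treat the annuli $A_p=\{1/p\le\abs z\le p\}$, $p=2,3,\dots$, one
after another. When the turn of $A_p$ comes, first set $\zeta_k=1$ for the next
indices $k$ until $R_k\ge p^3$. From then on, put
$s_k=(2^{-15}p^{-2}/R_k)^{\alpha/2}$, and choose each new $\zeta_k$ to be a point
of $A_p$ that is not covered by the disks $D(\zeta_i,s_i)$ already chosen for this
annulus. The $s_k$ are nonincreasing, so the disks $D(\zeta_k,s_k/2)$ are
disjoint. They lie in a bounded set, while $\sum s_k^2=\infty$ by \eqref{4.1}. So
after finitely many steps $A_p$ is covered, and we go on to $A_{p+1}$. For the
points chosen in $A_p$, we have $1/R_k\le\abs{\zeta_k}\le R_k/2$,
$s_k\le\rho_k^{\alpha/2}$, and $\rho_k\le1/p$. For the other indices,
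$\rho_k\le1/R_k$. This proves claim 3, and with it Theorem~2.

\end{document}
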